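\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{shah}{Theorem A}
\newtheorem*{cohen}{Theorem B}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}

\title[Complex zeros of eigenfunctions]{Complex zeros of eigenfunctions on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the holomorphic extensions of the Laplace eigenfunctions of a compact hyperbolic manifold of any dimension. We show that their zero varieties equidistribute as the frequency $\lambda$ grows, with no exceptional subsequence. This is deduced from the fact that eigenfunctions cannot be exponentially small on an open set. As consequences, the order of vanishing is $o(\lambda)$ and real nodal sets do not concentrate.
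\end{abstract}

\maketitle

\section*{Introduction}

Let $\HH^{n+1}$, $n\geq1$, be real hyperbolic space, seen as a sheet of the hyperboloid $\langle z,z\rangle=-1$, and let $M=\Gamma\backslash\HH^{n+1}$ be a compact hyperbolic manifold. The geodesic with unit initial vector $v$ at $z$,
\[
\gamma_v(t)=z\cosh t+v\sinh t,
\]
makes sense for complex $t$. The points $\gamma_v(i\tau)$, $0\leq\tau<\pi/2$, fill an open subset of the complex quadric, whose quotient by $\Gamma$ is the \emph{Grauert tube} $M_\C$. We regard $\tau$ as a function on $M_\C$. It is plurisubharmonic and $\tau^2$ is strictly plurisubharmonic \cite{GS}, so the positive current
\[
T=\frac i\pi\partial\bar\partial\tau
\]
has full support.

By an \emph{eigenfunction of frequency} $\lambda\geq1$ we mean a solution of
\[
-\Delta\psi=(\lambda^2+n^2/4)\psi,\qquad \|\psi\|_{L^2(M)}=1 .
\]
It extends holomorphically to $M_\C$, and its \emph{normalised modulus} $\hat\psi=e^{-\lambda\tau}|\psi|$ satisfies
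\begin{equation}\label{upper}
\sup_K\hat\psi\leq C_K\lambda^{C}
\end{equation}
on every compact set $K\subset M_\C$ (we recall the proof in Section 2). The zero variety $Z_\psi\subset M_\C$ carries the integration current $[Z_\psi]=\frac i\pi\partial\bar\partial\log|\psi|$.

Our subject is the behaviour of $Z_\psi$ for large $\lambda$. The paper has three sections.

Section 1 concerns linear statistics. For a smooth compactly supported form $\varphi$ of bidegree $(n,n)$ on $M_\C$, write $I_\psi(\varphi)=\int_{Z_\psi}\varphi$.

\begin{theorem}\label{LS}
For every $\varphi$ and every $\delta>0$ there exists $\lambda_0$ such that all eigenfunctions of frequency $\lambda\geq\lambda_0$ satisfy
\[
\Bigl|\frac1\lambda I_\psi(\varphi)-\int_{M_\C}\varphi\wedge T\Bigr|\leq\delta .
\]
\end{theorem}

In particular there are no holes: a given open subset of $M_\C$ meets $Z_\psi$ as soon as $\lambda$ is large.

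Zelditch \cite{Ze} proved this limit formula, on real analytic manifolds with ergodic geodesic flow, for a subsequence of density one of an orthonormal basis. Nonnenmacher and Voros \cite{NV} had obtained a similar result for quantum maps. The subsequence comes from the quantum ergodicity theorem. It could be removed in negative curvature if one knew the quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS}, which is open even in constant curvature (see \cite{No}). It is enough, in fact, to know that semiclassical measures have full support. This was proved for surfaces by Dyatlov and Jin \cite{DJ} (see \cite{DJN} for variable curvature). In higher dimension, Kim and Miller \cite{KM} showed that the support contains the unit sphere bundle of a compact immersed totally geodesic submanifold of dimension at least two.

Thus Theorem~\ref{LS} follows from earlier work when $M$ has no proper submanifold of that kind. To our knowledge it was open in the remaining case. That case includes, in dimension at least three, all arithmetic manifolds defined by quadratic forms and all Gromov--Piatetski-Shapiro manifolds.

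There are also consequences on $M$ itself. Let $\theta_n$ be the mean of $|v_1|$ over the unit sphere of $\R^{n+1}$.

\begin{corollary}\label{real}
Let $\psi$ run through any sequence of eigenfunctions with $\lambda\to\infty$.
\begin{itemize}
\item[(a)] For every non-empty open set $U\subset M$, $\|\psi\|_{L^2(U)}\geq e^{-o(\lambda)}$.
\item[(b)] The maximal order of vanishing of $\psi$ on $M$ is $o(\lambda)$.
\item[(c)] If the $\psi$ are real, then for every smooth $\phi\geq0$ on $M$,
\[
\limsup\frac1\lambda\int_{Z_\psi\cap M}\phi\,d\mathcal H^n\leq\frac1{\pi\theta_n}\int_M\phi\,d\mathrm{vol}.
\]
\end{itemize}
\end{corollary}

The general bounds of Donnelly and Fefferman \cite{DF} are $e^{-C\lambda}$ in (a) and $C\lambda$ in (b), and both are attained on the round sphere. In negative curvature Hezari \cite{He} gained a power of $\log\lambda$ in (b), again along a subsequence of density one.

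In Section 2 we turn to the maximum modulus. Our starting point is the proof of the large deviation theorem for Gaussian analytic functions in the ball by Buckley, Massaneda and Pridhnani \cite{BMP}, which builds on \cite{ST} and \cite{SZZ}. They control the zeros with a single piece of information: on each small ball, the maximum of the normalised function is not exponentially small. This is far weaker than equidistribution of mass, or even than full support, and we prove that it holds for every eigenfunction.

\begin{theorem}\label{max}
For every non-empty open set $U\Subset M_\C$ and every $\delta>0$ there exists $\lambda_0$ such that all eigenfunctions of frequency $\lambda\geq\lambda_0$ satisfy
\[
\sup_U\hat\psi\geq e^{-\delta\lambda}.
\]
\end{theorem}

The proof attaches to a sequence of eigenfunctions the closed, flow invariant set of directions along which it is not exponentially small. Section 3 shows that this set has no holes. There we use a Beurling--Malliavin multiplier followed by a harmonic measure estimate, a device introduced by Bourgain and Dyatlov \cite{BD} and extended to higher dimension by Cohen \cite{Co}. The idea of combining it with the rigidity of unipotent flows comes from \cite{ADM} and \cite{KM}, and that of working in a preferred direction appears in \cite{DJe}.

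What is new is that, on the exponential scale, it is enough to reach a contradiction at one point of the set, and only a bounded piece of its orbit matters. We can therefore choose the point on a maximal totally geodesic submanifold and continue analytically in a normal direction, where that submanifold causes no obstruction. The argument gives no rate in $\lambda$. It does not show that semiclassical measures have full support, and it does not cover variable curvature.

We end with some conventions. We write $A\preceq B$ when $A\leq C\lambda^CB$, where $C$ may depend on all the parameters that are fixed as $\lambda\to\infty$. A quantity is \emph{negligible} if it is $O(e^{-\delta\lambda})$ for some $\delta>0$, and \emph{uniformly negligible} on a set if the same bound holds throughout that set. We put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Passing to a double cover, we assume that $M$ is orientable.

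\section{Linear statistics}

In this section we take Theorem~\ref{max} for granted. Let $dv$ be the measure on the unit tangent bundle $SM$ given by the volume of $M$ and the uniform probability on the fibres. Theorem~\ref{LS} and Corollary~\ref{real} both come from the next lemma.

\begin{lemma}\label{mean}
Along any sequence of eigenfunctions with $\lambda\to\infty$:
\begin{itemize}
\item[(a)] $\lambda^{-1}\log\hat\psi\to0$ in $L^1_{loc}(M_\C)$;
\item[(b)] $\int_{SM}\bigl|\lambda^{-1}\log|\psi(\gamma_v(i\tau))|-|\tau|\bigr|\,dv\to0$, uniformly for $|\tau|\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{LS}]
By Stokes' theorem,
\[
\frac1\lambda I_\psi(\varphi)-\int_{M_\C}\varphi\wedge T=\int_{M_\C}\frac{\log\hat\psi}{\lambda}\,\frac i\pi\partial\bar\partial\varphi ,
\]
and this tends to $0$ along every sequence by Lemma~\ref{mean}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{real}]
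(a) Lemma~\ref{mean}(b) with $\tau=0$ gives $\int_M|\log|\psi||\,d\mathrm{vol}=o(\lambda)$. Now apply Jensen's inequality on $U$.

(b) Suppose that, along a subsequence, $\psi$ vanishes to order at least $\delta\lambda$ at points converging to $z\in M$. By \eqref{upper}, $|\psi|\leq e^\lambda$ on a fixed coordinate ball around $z$ in $M_\C$. The Schwarz lemma then makes $\psi$ uniformly negligible on a smaller ball, contradicting Theorem~\ref{max}.

(c) Take $\eta,\beta\geq0$ in $C_c^\infty(-1,1)$ with $\int\eta=1$ and $\beta(0)=1$, and let
\[
\Xi_v(t+i\tau)=\eta(t)\,\phi(\gamma_v(t))\,\beta(\tau).
\]
We use Crofton's formula, and then bound the sum over the real zeros of $\psi\circ\gamma_v$ by the sum over all its complex zeros:
\begin{align*}
\theta_n\int_{Z_\psi\cap M}\phi\,d\mathcal H^n&=\int_{SM}\ \sum_{t\in\R:\ \psi(\gamma_v(t))=0}\Xi_v(t)\,dv\\
&\leq\frac1{2\pi}\int_{SM}\iint\log|\psi(\gamma_v(t+i\tau))|\,\Delta\Xi_v\,dt\,d\tau\,dv .
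\end{align*}
By Lemma~\ref{mean}(b) and the invariance of $dv$ under the geodesic flow, the logarithm can be replaced by $\lambda|\tau|$ with an error $o(\lambda)$. Since $\Delta|\tau|$ is twice the length measure on $\R$, the right hand side equals $\frac\lambda\pi\int_M\phi\,d\mathrm{vol}+o(\lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mean}]
(a) We argue as in \cite{BMP}. Let $K$ be a compact subset of a coordinate chart and let $\delta>0$. Choose $\rho$ so small that $\tau$ oscillates by at most $\delta$ on each ball of radius $3\rho$ centred in $K$. Cover $K$ by $O(\rho^{-2n-2})$ balls $B_j$ of radius $\rho$ centred in $K$.

For large $\lambda$, Theorem~\ref{max} gives points $\zeta_j\in B_j$ with $\hat\psi(\zeta_j)\geq e^{-\delta\lambda}$. Since $\log|\psi|$ is subharmonic, the mean of $\lambda^{-1}\log\hat\psi$ over $B(\zeta_j,2\rho)$ is at least $-2\delta$. By \eqref{upper} this function is at most $\delta$ on that ball, so the mean of its absolute value is at most $4\delta$. As $B_j\subset B(\zeta_j,2\rho)$, adding over $j$ gives $\int_K|\lambda^{-1}\log\hat\psi|\leq C_K\delta$.

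(b) The function $\lambda^{-1}\int_{SM}\log|\psi(\gamma_v(t+i\tau))|\,dv$ is subharmonic on $|\tau|<\pi/2$ and independent of $t$, hence convex in $\tau$. By (a) it tends to $|\tau|\operatorname{vol}(M)$ in $L^1_{loc}$ away from $\tau=0$. By convexity the convergence is uniform on $[-1,1]$. Together with \eqref{upper}, this proves (b).
\end{proof}

\section{The maximum modulus}

From now on we fix a sequence of eigenfunctions with $\lambda\to\infty$, and all negligibility statements refer to it.

We use the half-space model $\{(x,y):x\in\R^n,\ y>0\}$. The group $G$ of orientation preserving isometries acts on $\R^n\cup\{\infty\}$ by M\"obius maps. Let
\[
n_b(x)=x+b,\qquad a_t(x)=e^tx,\qquad \bar n_\xi=\iota\, n_{\xi/2}\,\iota,\quad\text{where }\iota(x)=x/|x|^2 .
\]
Then $\bar n_\xi$ fixes $0$ and sends $\infty$ to $2\xi/|\xi|^2$, and
\begin{equation}\label{comm}
n_ba_t=a_tn_{e^{-t}b},\qquad \bar n_\xi a_t=a_t\bar n_{e^t\xi}.
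\end{equation}
Let $H_0$ be the subgroup fixing $0$ and $\infty$, and let $\X=\Gamma\backslash G$. An element $g\in\X$ determines the oriented geodesic from $g0$ to $g\infty$, and right multiplication by $a_t$ covers the geodesic flow.

Put $s=n/2+i\lambda$. The spherical principal series acts unitarily on $L^2(\R^n)$ by
\[
\pi(h)v(x)=|Dh^{-1}(x)|^s\,v(h^{-1}x),
\]
where $|Dh^{-1}|$ is the conformal factor. Its spherical vector is $v_0=(1+|x|^2)^{-s}$. The lift of $\psi$ to $\X$ generates a copy of $\pi$ in $L^2(\X)$. Hence there is a linear map $v\mapsto F_v$, a fixed multiple of an isometry, such that
\[
F_{\pi(h)v}(g)=F_v(gh),\qquad F_{v_0}(g)=\psi(g(0,1)).
\]
Fix an integer $m>\frac12\dim G$ and let $\|v\|$ be the $C^m$ norm of $v/v_0$ on the sphere $\R^n\cup\{\infty\}$. The Lie algebra acts on $v/v_0$ by first order operators with coefficients $O(\lambda)$. So Sobolev's inequality on the compact manifold $\X$ gives, as in \cite{BR},
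\begin{equation}\label{sob}
\sup_\X|F_v|\leq C\lambda^m\|v\| .
\end{equation}
In particular $v\mapsto F_v(g)$ is a tempered distribution on $\R^n$, with bounds that are polynomial in $\lambda$ and uniform in $g$.

For a point $\zeta=(b,y)$ we have $\psi(\zeta)=F_v(\mathrm{id})$ with $v=\bigl((y^2+|x-b|^2)/y\bigr)^{-s}$. In the hyperboloid model the base of this power is $-\langle\zeta,\hat x\rangle$, where $\hat x$ is a future null vector. Its real part remains positive for $\zeta$ in the tube, and this gives the holomorphic extension of $\psi$. With $p_w=(w+|x|^2)^{-s}$ we obtain
\begin{equation}\label{leaf}
\psi(g(0,y))=y^sF_{p_{y^2}}(g),\qquad|\arg y|<\pi/2 .
\end{equation}
At the point $g(0,y)$ we have $\tau=|\arg y|$, and every point of $M_\C$ has this form with $y=e^{i\tau}$.

Now $p_w/v_0=(1+(w-1)q)^{-s}$, where $q=(1+|x|^2)^{-1}$ is smooth on the sphere and takes values in $[0,1]$. Therefore \eqref{sob} gives
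\begin{equation}\label{pw}
|F_{p_w}(g)|\preceq\langle w\rangle^C\exp\bigl(\lambda\max(\arg w,0)\bigr),
\end{equation}
uniformly for $w$ at a fixed positive distance from $(-\infty,0]$. Formulas \eqref{leaf} and \eqref{pw} prove \eqref{upper}.

We shall test against the Gaussians
\[
G_{b,\xi}(x)=\exp\bigl(i\lambda\,\xi\cdot(x-b)-\lambda|x-b|^2/2\bigr).
\]
Let $W(g;b,\xi)=F_{G_{b,\xi}}(g)$ and $\Theta(g)=W(g;0,0)$. Since $W(g;b,\xi)=W(gn_b;0,\xi)$, we have $|W(g;b,\xi)|\preceq\langle\xi\rangle^m$ uniformly in $g$ and $b$. Define the open set
\[
\OO=\{g\in\X:\ \Theta\text{ is uniformly negligible on a neighbourhood of }g\}.
\]

Theorem~\ref{max} rests on the following two lemmas.

\begin{lemma}\label{laplace}
If $\hat\psi$ is uniformly negligible on a non-empty open subset of $M_\C$, then $\OO\neq\emptyset$.
\end{lemma}

\begin{lemma}\label{main}
If $\OO\neq\emptyset$, then $\OO=\X$.
\end{lemma}

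\begin{proof}[Proof of Theorem~\ref{max}]
If the statement fails, the hypothesis of Lemma~\ref{laplace} holds for some sequence of eigenfunctions. Then $\OO=\X$, and by compactness $\Theta$ is uniformly negligible on $\X$. This is impossible, because $\|\Theta\|_{L^2(\X)}$ is a fixed multiple of $\|G_{0,0}\|_{L^2(\R^n)}=(\pi/\lambda)^{n/4}$.
\end{proof}

Lemma~\ref{main} is proved in Section 3.

\begin{proof}[Proof of Lemma~\ref{laplace}]
By \eqref{leaf}, there are a non-empty open set $\mathcal W\subset\X$ and a disc in the upper half-plane such that $w^{i\lambda}F_{p_w}(g)$ is uniformly negligible for $g\in\mathcal W$ and $w$ in the disc. This function is holomorphic in $w$. By \eqref{pw} it is $\preceq1$ on compact subsets of the upper half-plane. By the two constants theorem it is uniformly negligible on each such subset, for $g\in\mathcal W$.

Let $\mathcal C$ be the contour that runs horizontally from $-\infty-i$ to $-i$, along the right unit half-circle to $i$, vertically to $4i$, and horizontally to $-\infty+4i$. Hankel's formula for $1/\Gamma(s)$ gives
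\[
G_{0,0}=\frac{\Gamma(s)(\lambda/2)^{1-s}}{2\pi i}\int_{\mathcal C}e^{\lambda w/2}p_w\,dw,
\]
and the integral converges in the norm $\|\cdot\|$. Since $|\Gamma(s)|\preceq e^{-\pi\lambda/2}$,
\[
|\Theta(g)|\preceq\int_{\mathcal C}e^{\lambda(\re w-\pi)/2}|F_{p_w}(g)|\,|dw| .
\]
By \eqref{pw} the integrand is $\preceq\langle w\rangle^Ce^{\lambda E(w)}$, where
\[
E(w)=\tfrac12\re w+\max(\arg w,0)-\tfrac\pi2 .
\]
On the four pieces of $\mathcal C$ we have:
\begin{itemize}
\item $E=(\re w-\pi)/2\leq-1$ where $\operatorname{Im}w\leq0$;
\item $E(e^{i\vartheta})\leq-\frac12(\frac\pi2-\vartheta)$ for $0\leq\vartheta\leq\pi/2$;
\item $E=0$ on $[i,4i]$;
\item $E(4i-t)\leq-t/4$ for $t\geq0$.
\end{itemize}
So the integral is negligible outside a compact arc of $\mathcal C$ contained in the upper half-plane. On that arc $E\leq0$, and the integrand is $e^{\lambda E(w)}|w^{i\lambda}F_{p_w}(g)|$, which is negligible by the first paragraph. Hence $\mathcal W\subset\OO$.
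\end{proof}

We shall also need to know that $\OO$ depends only on the geodesic, and that it controls all the Gaussians. This is an instance of the invariance of the analytic microsupport \cite{Sj}. We include a proof because we need uniformity in $g$.

\begin{lemma}\label{packets}
\begin{itemize}
\item[(a)] If $\Theta(gn_b)$ is uniformly negligible for $b$ near $0$, then $gH_0\subset\OO$. In particular $\OO H_0=\OO$.
\item[(b)] If $gn_b\bar n_\xi\in\OO$, then $W$ is uniformly negligible on a neighbourhood of $(g,b,\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $\Theta(g_0n_b)$ is uniformly negligible for $b$ near $0$, and let $h_0n_{b_0}\bar n_{\xi_0}\in H_0$. We claim that $W(g_0h;b,\xi)$ is uniformly negligible for $(h,b,\xi)$ near $(h_0,b_0,\xi_0)$. Part (a) is the case $b_0=\xi_0=0$. Part (b) is the case $h_0=(n_{b_0}\bar n_{\xi_0})^{-1}$.

The function $b\mapsto\Theta(g_0n_b)$ extends to an entire function on $\C^n$, whose value at $b+i\xi$ is $e^{\lambda|\xi|^2/2}W(g_0;b,\xi)$. The two constants theorem, applied on complexified real lines, gives $\eta>0$ such that
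\begin{equation}\label{near}
W(g_0;b',\xi')\ \text{ is uniformly negligible for }|b'|+|\xi'|\leq\eta .
\end{equation}

We have $W(g_0h;b,\xi)=F_v(g_0)$ with $v=\pi(h)G_{b,\xi}$. Note that $h_0b_0=0$. Near the origin $v=ae^{\lambda\Phi}$, where $a$ and $\Phi$ are holomorphic, independent of $\lambda$ and continuous in $(h,b,\xi)$, and $\re\Phi\leq0$ at real points.

For the parameters $(h_0,b_0,\xi_0)$ we have $\re\Phi(x)\leq-c|x|^2$ for small real $x$, and $d\Phi(0)=0$. To see the latter, let $x_0=b_0+2\xi_0/|\xi_0|^2$, so that $h_0x_0=\infty$. The phase of $G_{b_0,\xi_0}$ has the same gradient at $b_0$ as that of $|x-x_0|^{-2s}$ (read as $1$ if $\xi_0=0$), and $\pi(h_0)$ sends this function to a constant.

Choose a small $\rho<\eta/4$ and a cut-off $\chi$ supported in $|x|\leq\rho$ and equal to $1$ on $|x|\leq\rho/2$. For parameters close enough to $(h_0,b_0,\xi_0)$:
\begin{itemize}
\item $|d\Phi|\leq\eta/8$ on the complex ball of radius $2\rho$;
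\item $\re\Phi\leq-c'<0$ for real $x$ with $\rho/4\leq|x|\leq\rho$;
\item $\|(1-\chi)v\|$ is uniformly negligible.
\end{itemize}
By \eqref{sob} we may replace $v$ by $\chi v$. The usual expansion in Gaussians gives
\begin{equation}\label{resol}
F_{\chi v}(g_0)=c_n\lambda^{3n/2}\iint\langle\chi v,G_{b',\xi'}\rangle\,W(g_0;b',\xi')\,db'\,d\xi' .
\end{equation}

The coefficient $\langle\chi v,G_{b',\xi'}\rangle$ is uniformly negligible for $|b'|+|\xi'|\geq\eta$. This is clear if $|b'|\geq\eta/2$. If $|\xi'|\geq\eta/2$, deform the domain of integration by
\[
x\mapsto x-i\eps_1\chi_1(x)\,\xi'/|\xi'|,\qquad\eps_1=\min(\rho,\eta/8),
\]
where $0\leq\chi_1\leq1$ is supported in $|x|<\rho/2$ and equals $1$ on $|x|\leq\rho/4$. On the new domain the real part of the exponent is at most $\lambda(\re\Phi(x)-\eps_1\chi_1(x)\eta/4)$, which is at most $-c''\lambda$.

Integration by parts shows that the coefficient is also $\preceq(1+|b'|+|\xi'|)^{-l}$ for every $l$. Taking the geometric mean of the two bounds, we see that the region $|b'|+|\xi'|\geq\eta$ contributes a negligible amount to \eqref{resol}. By \eqref{near}, so does its complement.
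\end{proof}

\section{Absence of holes}

This section is devoted to Lemma~\ref{main}. Suppose, to reach a contradiction, that both $\OO$ and $\Ss=\X\setminus\OO$ are non-empty. The set $\Ss$ is compact and invariant under $H_0$. Fix a Riemannian distance $d$ on $\X$ and let $\Ss_\sigma=\{g:d(g,\Ss)\leq\sigma\}$.

The first ingredient says that, at suitable points, $\Ss$ is thin along all lines outside a proper subspace. The subspace is the same for the stable and the unstable directions.

\begin{lemma}\label{thin}
There exist a linear subspace $V\subsetneq\R^n$ and an $a_t$-invariant probability measure $\mm$ on $\Ss$ such that, for $\mm$-almost every $g$ and every $e\notin V$, the sets
\[
\{t\in\R:gn_{te}\in\Ss\}\quad\text{and}\quad\{t\in\R:g\bar n_{te}\in\Ss\}
\]
have Lebesgue measure zero.
\end{lemma}

Let $\xi^\perp$ be the orthogonal projection of $\xi$ onto $V^\perp$. For $\xi\neq0$ put
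\[
g[\xi]=g\bar n_\xi a_{-\log|\xi|}=ga_{-\log|\xi|}\bar n_{\xi/|\xi|}.
\]
Then $g[\xi]\in\Ss$ if and only if $g\bar n_\xi\in\Ss$, and
\begin{equation}\label{scale}
g[r\xi]=(ga_{-\log r})[\xi],\qquad r>0 .
\end{equation}
We say that $f$ is a \emph{multiplier} if $f(\xi)=\int_{|x|\leq1}\phi(x)e^{i\xi\cdot x}dx$ for some $\phi\in L^2$. The second ingredient provides multipliers that decay in the direction $V^\perp$ on $\Ss$.

\begin{lemma}\label{mult}
There is a constant $C_0\geq1$, depending only on $n$, with the following property. For every $A>0$ there exist $\sigma,\kappa_0>0$ such that, whenever $0<\kappa\leq\kappa_0$, $R\geq4$ and $\kappa\log4R\leq A$, there is a set $E\subset\Ss$ with $\mm(E)\geq3/4$ on which the following holds. Each $g\in E$ admits a multiplier $f$ with $|f(0)|\geq1/2$, $|f|\leq C_0$ on $\R^n$, and
\[
|f(\xi)|\leq C_0e^{-\kappa|\xi^\perp|}\quad\text{if }4\leq|\xi|\leq R\text{ and }g[\xi]\in\Ss_\sigma .
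\]
\end{lemma}

We first deduce Lemma~\ref{main} from these two statements.

\begin{proof}[Proof of Lemma~\ref{main}]
\emph{Step 1: choice of the parameters.} Let
\[
C_1=\log C_0+5,\qquad r=3+\sqrt{2(C_1+2)} .
\]
For $D\geq1$ let $E_D$ be the closed set of those $g$ for which there is $x_1\in V^\perp$ with $|x_1|\leq D$ and
\begin{equation}\label{hole}
d(gn_b,\Ss)\geq1/D\quad\text{whenever }|b-x_1|\leq r+4 .
\end{equation}
By Lemma~\ref{thin}, for $\mm$-almost every $g$ the open set $\{b:gn_b\in\OO\}$ contains a ball centred on $V^\perp$. By \eqref{comm}, replacing $g$ by $ga_{-t}$ dilates this set by $e^t$. So $ga_{-t}\in\bigcup_DE_D$ for all large $t$. Since $\mm$ is invariant, the union has full measure. Fix $D$ with $\mm(E_D)>1/2$.

There is an absolute constant $C_2\geq 1$ such that, for $0<\kappa\leq1$ and $2\leq l\leq D$, the harmonic measure at $0$ of the slit $[l-1,l+1]$ in the strip $|\operatorname{Im}z|<\kappa$ is at least $e^{-C_2D/\kappa}$. This follows from Harnack's inequality along a chain of $O(D/\kappa)$ discs. Apply Lemma~\ref{mult} with
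\[
A=C_2D+\log\bigl(64(C_1+2)\bigr)
\]
to get $\sigma$ and $\kappa_0$. By \eqref{scale} and uniform continuity there is $c\in(0,1/2)$ such that
\begin{equation}\label{nearby}
g[\xi]\notin\Ss_\sigma,\quad|\xi'-\xi|\leq c|\xi|\quad\Longrightarrow\quad d(g[\xi'],\Ss)\geq\sigma/2 .
\end{equation}
Choose $0<\kappa\leq\min(\kappa_0,c^2/2)$ and set
\begin{equation}\label{R}
R=16(C_1+2)\,e^{C_2D/\kappa},\qquad\theta=8/R,
\end{equation}
with $\kappa$ so small that $\theta\leq c/2$. Then $\kappa\log4R\leq A$, and Lemma~\ref{mult} provides the set $E$.

By the definition of $\OO$, Lemma~\ref{packets}(b) and compactness, there is $\delta>0$ such that
\begin{align}
|\Theta(g)|&\leq Ce^{-\delta\lambda}&&\text{if }d(g,\Ss)\geq1/D,\label{d1}\\
|W(g;b,\xi')|&\leq Ce^{-\delta\lambda}&&\text{if }|b|\leq\delta,\ \ 1\leq|\xi'|\leq2R,\ \ d(g[\xi'],\Ss)\geq\sigma/2 .\label{d2}
\end{align}
Fix $\eps>0$ with $\eps<\theta$ and $\eps R^2\leq\delta$. Since $\mm$ is invariant and $\mm(E_D)+\mm(E)>1$, we can choose
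\[
g\in E_D\cap\Ss\quad\text{such that}\quad g'=ga_{\log(1/\eps)}\in E .
\]
Let $x_1$ be as in \eqref{hole}. Then $|x_1|>r+4$, because $g\in\Ss$. Let $f$ be the multiplier attached to $g'$. All these objects are independent of $\lambda$. Finally, put
\[
k=\eps\lambda,\qquad N=\lceil k\rceil,\qquad\F u(\xi)=\int_{\R^n}u(x)e^{ik\xi\cdot x}dx .
\]

\emph{Step 2: a function with a hole and a thin spectrum.} Fix $b\in\R^n$ with $|b|\leq1$. All the estimates below are uniform in $b$. Define
\[
u(x)=F_{v_x}(g),\qquad v_x(x')=e^{-k|x'-x|^2/(2\theta)},\qquad u_0(x)=e^{-k|x-b|^2/2}u(x).
\]
By \eqref{sob}, $|u|\preceq1$ on $\R^n$.

With $S=\theta/\eps>1$, the Gaussian $v_x$ is a multiple of $\int e^{-\lambda|b'-x|^2/(2(S-1))}G_{b',0}\,db'$, by a factor $\preceq1$. Moreover $\lambda/(S-1)\geq k/\theta$. If $|x-x_1|\leq r+3$, then \eqref{hole} and \eqref{d1} apply to $\Theta(gn_{b'})$ for $|b'-x|\leq1$. Hence
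\begin{equation}\label{uhole}
|u(x)|\preceq e^{-\delta\lambda}+e^{-k/(2\theta)}\preceq e^{-kR/16}\qquad\text{for }|x-x_1|\leq r+3 .
\end{equation}

Computing a Gaussian integral, we find
\begin{equation}\label{Fu}
|\F u_0(\xi)|=\Bigl(\frac{2\pi\theta}{k(1+\theta)}\Bigr)^{n/2}\exp\Bigl(-\frac{k\theta|\xi|^2}{2(1+\theta)}\Bigr)\,|F_v(g)|,
\end{equation}
where
\[
v(x)=\exp\Bigl(ik\,\eta\cdot(x-b)-\frac{k|x-b|^2}{2(1+\theta)}\Bigr),\qquad\eta=\frac\xi{1+\theta}.
\]
By \eqref{sob} and \eqref{R} it follows that
\begin{equation}\label{F1}
|\F u_0(\xi)|\preceq\langle\xi\rangle^me^{-2k|\xi|^2/R}\qquad\text{for all }\xi .
\end{equation}

For a better bound we pass to $g'$. We have $F_v(g)=\eps^{-s}F_{v(\cdot/\eps)}(g')$. With $S'=\frac1{\eps(1+\theta)}-1>0$,
\[
v(\cdot/\eps)=\Bigl(\frac\lambda{2\pi S'}\Bigr)^{n/2}\int e^{-\lambda|\xi'-\eta|^2/(2S')}G_{\eps b,\xi'}\,d\xi',
\]
and $\lambda/S'\geq k$. Suppose that $4\leq|\xi|\leq R$ and $g'[\xi]\notin\Ss_\sigma$. If $|\xi'-\eta|\leq c|\xi|/2$ then $|\xi'-\xi|\leq c|\xi|$, because $\theta\leq c/2$. For such $\xi'$, \eqref{nearby} and \eqref{d2} apply to $W(g';\eps b,\xi')$. Therefore
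\begin{equation}\label{F2}
|\F u_0(\xi)|\preceq e^{-\delta\lambda}+e^{-kc^2|\xi|^2/8}\preceq e^{-k\kappa|\xi|}\qquad\text{if }4\leq|\xi|\leq R,\ \ g'[\xi]\notin\Ss_\sigma .
\end{equation}

\emph{Step 3: analytic continuation.} Define $u_1$ by $\F u_1=f^N\F u_0$. Then $u_1=K*u_0$, where $K$ is supported in the ball of radius $N/k\leq2$. By Plancherel's theorem, $\|K\|_{L^1}\preceq C_0^k$. From \eqref{uhole} and the Gaussian factor in $u_0$ we get, for large $\lambda$,
\begin{align}
|u_1(x)|&\leq e^{k(C_1-R/16)}&&\text{if }|x-x_1|\leq r+1,\label{u1}\\
|u_1(x)|&\leq e^{k(C_1-(|x|-3)^2/2)}&&\text{if }|x|\geq r .\label{u2}
\end{align}

Next we estimate $e^{k\kappa|\xi^\perp|}|\F u_1(\xi)|$.
\begin{itemize}
\item For $|\xi|\leq4$ it is $\preceq C_0^ke^{4k}$.
\item For $4\leq|\xi|\leq R$ it is $\preceq C_0^k$. This follows from Lemma~\ref{mult} if $g'[\xi]\in\Ss_\sigma$, and from \eqref{F2} otherwise.
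\item For $|\xi|\geq R$ it is $\preceq C_0^k\langle\xi\rangle^me^{-k|\xi|}$, by \eqref{F1}.
\end{itemize}
The function $u_1$ is entire by \eqref{F1}, and Fourier inversion gives, for large $\lambda$,
\begin{equation}\label{u3}
|u_1(x+iy)|\leq e^{C_1k}\qquad\text{for }x\in\R^n,\ y\in V^\perp,\ |y|\leq\kappa .
\end{equation}

Let $|x|\leq r$ and $e=x_1/|x_1|\in V^\perp$. The function $z\mapsto u_1(x+ze)$ satisfies \eqref{u3} on the strip $|\operatorname{Im}z|\leq\kappa$. It satisfies \eqref{u1} on the slit $[|x_1|-1,|x_1|+1]$. By the two constants theorem and \eqref{R},
\[
\frac1k\log|u_1(x)|\leq C_1-\frac R{16}\,e^{-C_2D/\kappa}=-2 .
\]
Together with \eqref{u2} and the choice of $r$, this shows that $\|u_1\|_{L^1}\leq Ce^{-2k}$. Since $|f(0)|\geq1/2$,
\[
|\F u_0(0)|\leq2^N\|u_1\|_{L^1}\leq Ce^{-k}.
\]

Define $t$ by $e^{2t}=(1+\theta)/\eps$. For $\xi=0$, the function $v$ in \eqref{Fu} is $e^{st}\pi(a_tn_{b'})G_{0,0}$ with $b'=e^{-t}b$. We have thus proved that $\Theta(ga_tn_{b'})$ is uniformly negligible for $|b'|\leq e^{-t}$. By Lemma~\ref{packets}(a), $g\in\OO$. This contradicts $g\in\Ss$.
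\end{proof}

Two proofs are pending. For Lemma~\ref{thin} we use the following theorem of Shah \cite{Sh}, which relies on Ratner's classification of measures. Call \emph{closed plane} a totally geodesic subspace $L\subset\HH^{n+1}$ of dimension at least two whose stabiliser in $\Gamma$ acts cocompactly on it. There are countably many closed planes, since each is determined by a finitely generated subgroup of $\Gamma$.

\begin{shah}
Let $I$ be a compact interval and let $\alpha:I\to S\HH^{n+1}$ be an analytic curve whose forward endpoint on the boundary is not constant. Then there is a closed plane $L$ such that $\partial L$ contains the forward endpoints of all the $\alpha(t)$, and the images in $SM$ of the normalised parameter measure of $\alpha$ under the geodesic flow converge to the normalised Liouville measure of the quotient of $SL$.
\end{shah}

\begin{proof}[Proof of Lemma~\ref{thin}]
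Since $\Ss$ is $H_0$-invariant, it is the preimage of a closed flow invariant set $\Ss'\subset SM$. Say that a closed plane $L$ is \emph{full} if the image of $SL$ lies in $\Ss'$.

\emph{Claim:} if one of the two sets in the statement has positive measure for some $g\in G$ and $e\neq0$, then the circle $g(\R e\cup\{\infty\})$ lies in the boundary of a full plane.

Consider the second set. Apply Theorem A to the curve of unit vectors defined by $g\bar n_{te}$, on an interval $I$ that meets the set in positive measure. The forward endpoints describe an arc of the circle, so the whole circle lies in $\partial L$. At all times a fixed proportion of the curve lies in the closed set $\Ss'$. Hence $\Ss'$ has positive measure for the Liouville measure of the quotient of $SL$. That measure is ergodic and has full support in the quotient, so $L$ is full. The first set is treated in the same way after reversing time. This proves the Claim.

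If there are no full planes, take $V=\{0\}$ and any $a_t$-invariant probability measure on $\Ss$.

Otherwise let $L$ be a full plane of maximal dimension. Since $\OO\neq\emptyset$, we have $L\neq\HH^{n+1}$. So $\partial L=g_0(V\cup\{\infty\})$ for some $g_0\in G$ and some subspace $V\subsetneq\R^n$. Let $H$ be the stabiliser of $V\cup\{\infty\}$ in $G$. It contains the dilations $a_t$, and the orbit $\Gamma g_0H$ is a compact subset of $\Ss$. Let $\mm$ be the $H$-invariant probability measure on this orbit.

By maximality, every other full plane meets $L$ in a proper subspace of $L$ or not at all. There are countably many of them. So for almost every $g\in g_0H$, the only full plane containing the geodesic from $g0$ to $g\infty$ is $L$. For such $g$ and $e\notin V$, the circle $g(\R e\cup\{\infty\})$ passes through $g0$ and $g\infty$ and is not contained in $\partial L$. The Claim finishes the proof.
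\end{proof}

For Lemma~\ref{mult} we use the multidimensional Beurling--Malliavin theorem of Cohen \cite[Theorem 1.4]{Co}. We need only the case of a fixed radius for the spectrum.

\begin{cohen}
There exist $C_0\geq1$ and $c_0>0$, depending only on $n$, with the following property. Let $\omega:\R^n\to(-\infty,0]$ be smooth, vanish for $|\xi|\leq2$, and satisfy $|D^a\omega(\xi)|\leq\langle\xi\rangle^{1-a}$ for $0\leq a\leq3$. Assume also that
\[
\int_0^\infty\frac{\omega^*(r)}{1+r^2}\,dr\leq1,\qquad\text{where}\quad\omega^*(r)=\sup_{|\xi|=r}\int_{1/2}^2|\omega(t\xi)|\,dt .
\]
Then there is a multiplier $f$ with $|f(0)|\geq1/2$ and $|f|\leq C_0e^{c_0\omega}$ on $\R^n$.
\end{cohen}

\begin{proof}[Proof of Lemma~\ref{mult}]
For $0<\sigma\leq1$ let $q_\sigma(\xi)=(|\xi^\perp|^2+\sigma^2|\xi|^2)^{1/2}$. For a unit vector $e$ let
\[
\beta_\sigma(g,e)=q_\sigma(e)\,\bigl|\{t\in[1/2,2]:g[te]\in\Ss_{2\sigma}\}\bigr|,\qquad\beta_\sigma(g)=\sup_{|e|=1}\beta_\sigma(g,e).
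\]
The function $\beta_\sigma(g,e)$ is bounded and upper semicontinuous. As $\sigma\downarrow0$ it decreases to
\[
|e^\perp|\,\bigl|\{t\in[1/2,2]:g\bar n_{te}\in\Ss\}\bigr| .
\]
By Lemma~\ref{thin}, for $\mm$-almost every $g$ this limit vanishes for all $e$. By Dini's theorem, $\beta_\sigma(g)\to0$ for those $g$. So we can fix $\sigma$ with
\[
\int\beta_\sigma\,d\mm\leq\frac{c_0}{8A}.
\]

Let $\chi:\X\to[0,1]$ be smooth, equal to $1$ on $\Ss_\sigma$ and supported in $\Ss_{2\sigma}$. Let $\varrho:\R\to[0,1]$ be smooth, equal to $1$ on $[4,R]$ and supported in $[2,2R]$, with $|r^a\varrho^{(a)}(r)|$ bounded independently of $R$ for $a\leq3$. For $g\in\Ss$ define
\[
\omega_g(\xi)=-\frac\kappa{c_0}\,q_\sigma(\xi)\,\chi(g[\xi])\,\varrho(|\xi|).
\]
By \eqref{scale} and the compactness of $\X$, we have $|D^a\omega_g(\xi)|\leq\kappa C_\sigma\langle\xi\rangle^{1-a}$ for $a\leq3$, with $C_\sigma$ independent of $g$ and $R$. Take $\kappa_0=1/C_\sigma$.

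The function $\omega_g^*(r)$ vanishes unless $1\leq r\leq4R$. By \eqref{scale}, it is at most $2c_0^{-1}\kappa\,r\,\beta_\sigma(ga_{-\log r})$. Hence
\[
\int_0^\infty\frac{\omega_g^*(r)}{1+r^2}\,dr\leq\frac{2\kappa}{c_0}\int_0^{\log4R}\beta_\sigma(ga_{-t})\,dt .
\]
Since $\mm$ is invariant and $\kappa\log4R\leq A$, the right hand side has mean at most $1/4$. Let $E$ be the set of $g\in\Ss$ for which it is at most $1$. Then $\mm(E)\geq3/4$. For $g\in E$, Theorem B applied to $\omega_g$ gives the required multiplier, because $q_\sigma(\xi)\geq|\xi^\perp|$.
\end{proof}

\end{document}
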